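\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hst}{h_{\mathrm{st}}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\im}{Im}

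\title[Rational points of bounded height]{A rank-free polynomial bound for rational points on abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a simple traceless abelian variety of height $h(A)$ over the function field of a complex curve. The theorems of Looper--Yap, made explicit by Gao--Gu, control the rational points whose N\'eron--Tate height is a small multiple of $h(A)$. For larger multiples they give a count that is exponential in the Mordell--Weil rank.

We prove that, for every $T$, the number of rational points of height at most $T\,h(A)$ is bounded by a polynomial in $h(A)$. The polynomial depends only on $T$, on $\dim A$ and on the gonality of the curve. The proof rests on two uniform statements over $\C(t)$: all slopes of the Hodge bundle of $A$ are comparable, and the points in question satisfy a differential equation that is independent of $A$. As an application, regulators grow faster than any exponential function of the rank.
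\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about counting rational points on an abelian variety without knowing its rank. Let $B$ be a smooth projective connected complex curve and let $K=\C(B)$. Let $(A,\lambda)$ be a polarized abelian variety of dimension $g$ over $K$, with N\'eron--Tate height $\hat h_\lambda$. Write $h(A)$ for the degree of the Hodge bundle of its N\'eron model, and $\hst(A)\le h(A)$ for its stable Faltings height. For $T>0$, set
\[
h^*(A):=\max\{h(A),1\},\qquad
\Sigma_T(A,\lambda):=\{P\in A(K):\hat h_\lambda(P)\le T\,h^*(A)\}.
\]
We call $A$ \emph{traceless} if $\mathrm{Tr}_{K/\C}(A)=0$. We are motivated by the following statement, which is of the kind suggested by Vojta's conjecture for fibre powers of the universal abelian variety.

\begin{conj}\label{ConjUniform}
If $A$ is $K$-simple and traceless, then $\#\Sigma_T(A,\lambda)$ is bounded in terms of $g$, $\gon(B)$ and $T$.
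\end{conj}

For small $T$ this comes down to the Geometric Uniform Boundedness Conjecture and the Lang--Silverman Conjecture. For elliptic curves the height bound is due to Hindry--Silverman \cite{HS}. Looper--Yap \cite[Thm.~1.1 and 1.2]{LY} proved both conjectures in every dimension, and Gao--Gu \cite{GG} gave a second proof with explicit constants; see also \cite{Huang}.

\begin{thm}[Looper--Yap]\label{ThmLY}
There is $c=c(g,\gon(B))>0$ such that every traceless $A$ satisfies $\#A(K)_{\mathrm{tor}}\le 1/c$, and $\hat h_\lambda(P)\ge c\max\{\hst(A),1\}$ whenever $P\in A(K)$ has Zariski dense multiples.
\end{thm}

Both proofs set the height of a point against a gain, of size about $h(A)$, at the places of bad reduction. So they stop at a small value of $T$. Beyond that value, a packing argument bounds $\#\Sigma_T$ by an exponential function of the rank. The Ogg--Shafarevich bound for the rank is linear in $h(A)$, so the resulting count is exponential in $h(A)$. Whether ranks are bounded is open even for non-constant elliptic curves over $\C(t)$, where rank $76$ occurs \cite{LZ}.

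\subsection{Main results}
Our main theorem replaces the exponential count by a polynomial one, for every $T$ and in every dimension.

\begin{thm}[Main Theorem]\label{ThmMain}
For all $g,d\ge1$ and $T>0$ there is $C=C(g,d,T)$ with the following property. If $\gon(B)\le d$ and $(A,\lambda)$ is a $K$-simple traceless polarized abelian variety of dimension $g$, then
\[
\#\Sigma_T(A,\lambda)\le \bigl(2h^*(A)\bigr)^{C}.
\]
\end{thm}

The bound does not involve the rank, the genus of $B$ or the degree of $\lambda$. Removing the hypothesis that $A$ is simple would prove boundedness of ranks. Indeed, if $E$ is a traceless elliptic curve of rank $r$ and $h(E')\to\infty$, then $\#\Sigma_1(E\times E')\gg h(E')^{r/2}$.

The two main steps of the proof are uniform statements over $K_0:=\C(t)$. The Hodge bundle of an abelian variety $A/K_0$ splits as $\bigoplus_i\cO_{\PP^1}(a_i)$, with $\sum_i a_i=h(A)$. Put $\mu(A):=\min_i a_i$, and let $S(A)$ be the set of places of bad reduction.

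\begin{thm}[Slopes of the Hodge bundle]\label{ThmSlope}
There is $\Lambda=\Lambda(g)$ such that every $K_0$-simple traceless $A/K_0$ of dimension $g$ satisfies
\[
1\le \#S(A)\le\Lambda\,\mu(A)\qquad\text{and}\qquad h(A)\le 2g\Lambda\,\mu(A).
\]
\end{thm}

\begin{thm}[A universal differential equation]\label{ThmODEIntro}
For all $g$ and $T$ there are integers $N,s$ and a non-zero differential polynomial $\Pi\in\Q\{X_1,\dots,X_s\}$ with the following property. Every $K_0$-simple traceless principally polarized $(A,\lambda)$ of dimension $g$ has an embedding in $\PP^N_{K_0}$ for which
\[
\Pi\bigl(x(P_1),\dots,x(P_s)\bigr)=0 .
\]
Here $x$ is any ratio of two coordinates, and $P_1,\dots,P_s$ are any points of $\Sigma_T(A,\lambda)$ at which its denominator is non-zero.
\end{thm}

Theorem~\ref{ThmMain} also has a uniform consequence. Let $\Reg(A,\lambda)$ be the Gram determinant of $\hat h_\lambda$ on $A(K)$ modulo torsion.

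\begin{cor}\label{CorReg}
For every $R\ge1$ there is $c=c(g,g(B),R)>0$ such that every $K$-simple traceless $(A,\lambda)$ of dimension $g$ and rank $r\ge1$ satisfies
\[
\Reg(A,\lambda)\ge c\,R^{\,r}\,h^*(A).
\]
\end{cor}

We do not prove Conjecture~\ref{ConjUniform}, and we prove nothing over number fields. Our constants are not explicit. The preprint \cite{Ent} refers to recent work of OpenAI on Vojta's conjecture; we have not seen that work, and nothing below depends on it.

\subsection{Strategy of the proof}
For Theorem~\ref{ThmSlope}, we form a Wronskian of the theta functions of a fixed level $m$, differentiating only in directions of smallest slope. It vanishes to high order at each bad place, and the maximum principle gives the result. The local reasons for this vanishing are those used by Looper--Yap \cite{LY} and Gao--Gu \cite[\S5, \S10]{GG}: a toric part, or an automorphism of the special fibre. The new point is to let the derivatives run along a subbundle of the Lie algebra.

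For Theorem~\ref{ThmODEIntro}, we view $(A;P_1,\dots,P_s)$ as a rational curve in a fixed variety $Y$. Suppose that a sequence of such curves has $e$ differentially independent coordinates. We show that $T_Y$ then has, along these curves, a subbundle of rank $e$ and almost non-negative degree. By Theorem~\ref{ThmSlope}, all but boundedly many directions of $T_Y$ are very negative. So $e$ is bounded independently of $s$, and the equation follows by taking $s$ large.

The auxiliary sections in this step are Green--Griffiths jet differentials \cite{GrG}. The probabilistic estimate that produces them is Demailly's \cite{Dem}; Cadorel \cite{Cad} has given an algebraic treatment. We need a refinement that controls the leading term along a subvariety of the jet space, and we prove it in full. This use of leading terms follows Faltings--W\"ustholz \cite{FW}.

Finally we count the solutions of the equation by B\'ezout's theorem, in the manner of Buium \cite{Bui}, Hrushovski--Pillay \cite{HP} and, most closely, Huang \cite{Huang}. The overall plan is parallel to the recent polynomial list bounds for Reed--Solomon codes, which also pass from a differential equation of bounded order to a B\'ezout count. Those bounds are due to Brakensiek, Chen, Putterman, Zhang and Zheng (see \cite{HKS}) and to Jeronimo \cite{Jer}.

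\subsection{Organization of the paper}
Section~\ref{SecPrelim} collects standard facts. Theorem~\ref{ThmSlope} is proved in \S\ref{SecSlope}. Section~\ref{SecJets} treats rational curves on an arbitrary projective variety, and \S\ref{SecODE} applies it to prove Theorem~\ref{ThmODEIntro}. The count is done in \S\ref{SecCount}. Theorem~\ref{ThmMain} and Corollary~\ref{CorReg} are proved in \S\ref{SecProofs}.

\section{Notation and preliminaries}\label{SecPrelim}

\subsection{The Hodge bundle}
Let $\cN$ be the N\'eron model of $A$ over $B$. The Hodge bundle is $\Lie(\cN)^\vee$. It is compatible with products. It is invariant under isogeny, because multiplication by a non-zero integer is \'etale on $\cN$.

Let $K'/K$ be finite, and let $\cN'$ be the N\'eron model of $A_{K'}$. The pull-back of $\Lie(\cN)$ is a subsheaf of $\Lie(\cN')$, so
\begin{equation}\label{EqBaseChange}
h(A_{K'})\le[K':K]\,h(A).
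\end{equation}
If $A_{K'}$ is semi-stable, for example if $K'=K(A[3])$, then $\hst(A):=h(A_{K'})/[K':K]$. Since all ramification is tame, \cite[Thm.~4.2]{Edi} gives, locally at each place,
\begin{equation}\label{EqEdi}
\Lie(\cN)=\Lie(\cN')\cap\Lie(A).
\end{equation}
Choosing a local basis of $\Lie(\cN')$ that consists of eigenvectors for inertia, we get
\begin{equation}\label{EqStable}
0\le\hst(A)\le h(A)\le\hst(A)+g\,\#S(A).
\end{equation}

Deligne's inequality \cite[Lem.~3.2]{Del} bounds the height of a semi-stable family by $\frac g2(2q-2+\#S')$. Here the base has genus $q$, the set $S'$ contains the bad places, and $2q-2+\#S'>0$. Let $K=K_0$. If $S(A)=\emptyset$, then $A$ is constant. Otherwise, apply the inequality over $K_0(A[3])$, taking for $S'$ the places above $S(A)$ and above two further points. This gives $\hst(A)\le\frac g2\#S(A)$. Hence
\begin{equation}\label{EqArakelov}
h(A)\le 2g\,\#S(A)\qquad\text{for all }A/K_0 .
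\end{equation}

\subsection{Heights}\label{SubsecHeights}
The height $h(y)$ of $y\in\PP^N(K)$ is the degree of the corresponding map $B\to\PP^N$. Unlike \cite{GG}, we do not divide by the gonality. Put $L_\lambda:=(1,\lambda)^*\mathcal P$, where $\mathcal P$ is the Poincar\'e bundle, and $\hat h_\lambda:=\frac12\hat h_{L_\lambda}$. By the Lang--N\'eron theorem, a traceless $A$ has finitely many $K$-points of bounded height.

Let $K/K_0$ be finite. We fix a projective embedding of each quasi-projective complex variety that occurs. The constants below depend only on these varieties and embeddings.
\begin{enumerate}
\item[(H1)] If $f\colon Y\to Y'$ is a morphism, then $h(f(y))\le C\,h(y)$ on $Y(K)$.
\item[(H2)] Let $A_{g,3}$ be the moduli space of principally polarized abelian varieties with symplectic level $3$ structure. In the Satake embedding, the height of a $K$-point is a fixed multiple of $\hst$ \cite[Ch.~V]{FC}.
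\item[(H3)] Let $(\cA,\lambda)$ be a polarized abelian scheme over a smooth variety $U$. If $P\in\cA(K)$ lies above $b\in U(K)$, then $h(P)\le C(\hat h_\lambda(P)+h(b)+[K:K_0])$. This is the Silverman--Tate estimate \cite[Thm.~A]{Sil}.
\end{enumerate}

\subsection{Weil restriction and Zarhin's trick}\label{SubsecTricks}
Let $[K:K_0]=d$ and $A_1=\Res_{K/K_0}A$, with the induced polarization. The identification $A(K)=A_1(K_0)$ preserves N\'eron--Tate heights, and $A_1$ is traceless if $A$ is. N\'eron models commute with Weil restriction \cite[\S7.6]{BLR}. So the Lie algebra of the N\'eron model of $A_1$ is the direct image of $\Lie(\cN)$, and Riemann--Roch gives
\begin{equation}\label{EqWeil}
h(A_1)=h(A)+g\,(g(B)-1+d).
\end{equation}

Put $Z(A):=A^4\times(A^\vee)^4$. By \cite[Lem.~B.1]{GG}, applied to $L_\lambda$, there are a principal polarization on $Z(A)$ and a $K$-isogeny $A^8\to Z(A)$ that pulls it back to the product of eight copies of $2\lambda$. The formula for this isogeny in \emph{loc.\ cit.}\ shows that it is a closed immersion on the fifth factor. We use that factor to regard $A$ as a subvariety of $Z(A)$. This embedding doubles heights.

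\section{Theta Wronskians and the slopes of the Hodge bundle}\label{SecSlope}

Theorem~\ref{ThmSlope} will follow from the next inequality.

\begin{prop}\label{PropTheta}
For each $G\ge1$ there is $c_1>0$, and for each sufficiently large even $m$ there is $\Lambda=\Lambda(G,m)$, with the following property. Let $(Z,\lambda)$ be principally polarized of dimension $G$ over $K_0$, with N\'eron model $\cN$. Let $\kappa\ge0$ and $w\le G$, and let $\ell_1,\dots,\ell_w\subseteq\Lie(\cN)$ be line subbundles of degree $\ge-\kappa$. Assume that no proper abelian subvariety of $Z_{\overline{K_0}}$ is tangent to all the $\ell_i$. Then
\[
c_1m\,\#S(Z)\le\tfrac12h(Z)+\Lambda\kappa .
\]
\end{prop}

Choose the coordinate $t$ so that $\infty\notin S:=S(Z)$. Over the affine line, let $\xi_i$ generate $\ell_i$ and let $\eta$ generate $\det\Lie(\cN)^\vee$. Put $L_m:=L_\lambda^{\otimes m/2}$, rigidified at the origin, and $R:=h^0(Z,L_m)=m^G$.

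\subsection{Construction of the Wronskian}
For a section $\theta$ of $L_m$, expand $\theta(\exp\sum_i s_i\xi_i)$ as a power series in $s_1,\dots,s_w$, using a local trivialization compatible with the rigidification. Let $\nu(\theta)\in\N^w\cup\{\infty\}$ be its least exponent in the degree-lexicographic order. This exponent and its coefficient do not depend on the trivialization.

The conditions $|\nu(\theta)|\ge j$ define a decreasing sequence of closed subsets in the vector bundle over $A_{G,3}$ that parametrizes $(\xi_1,\dots,\xi_w,\theta)$. The sequence is stationary. So there is $\Lambda(G,m)$ such that $|\nu(\theta)|\le\Lambda$ or $\nu(\theta)=\infty$.

In the second case $\theta$ vanishes on the Zariski closure of the formal subgroup generated by the $\xi_i$. This closure is an abelian subvariety, so our assumption forces $\theta=0$. Hence the non-zero sections have exactly $R$ distinct least exponents $\alpha_1,\dots,\alpha_R$, and $|\alpha_j|\le\Lambda$. All but finitely many fibres $Z_t$ have these same exponents.

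Locally on $\C\setminus S$, write $Z_t=\C^G/(\Z^G+\tau\Z^G)$ and $\eta=\gamma(t)\,dz_1\wedge\dots\wedge dz_G$. The functions
\[
\theta_a(\tau,z)=\sum_{n\in a+\Z^G}\exp\bigl(\pi\sqrt{-1}\,m\,(n^{\mathrm t}\tau n+2n^{\mathrm t}z)\bigr),\qquad a\in\tfrac1m\Z^G/\Z^G,
\]
form an orthogonal basis of $H^0(Z_t,L_m)$ for the cubist metric and Haar probability measure. Each has squared norm $\det(2m\im\tau)^{-1/2}$. Define
\[
D(t):=\det\bigl(\partial_\xi^{\alpha_j}\theta_a(\tau,0)\bigr)_{j,a},\qquad \Phi(t):=|D(t)|\,|\gamma(t)|^{-R/2}.
\]

The function $\Phi$ does not depend on the choice of $\tau$. Indeed, in a basis with least exponents $\alpha_1,\dots,\alpha_R$ the matrix of derivatives is triangular. So for general $t$ its determinant is an intrinsic linear form on $\det H^0(Z_t,L_m)$, whose norm is a fixed constant times $|D|(\det\im\tau)^{R/4}$. The quantity $|\gamma|^2\det\im\tau$ is also intrinsic, being a fixed constant times $|\int\eta\wedge\bar\eta|$.

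Thus $\log\Phi$ is subharmonic on $\C\setminus S$, and it is not identically $-\infty$. At infinity, each $\xi_i$ has a pole of order at most $\kappa$, and $\eta$ has a zero of order $h(Z)$. Therefore
\begin{equation}\label{EqInfinity}
\log\Phi(t)\le R\bigl(\tfrac12h(Z)+\Lambda\kappa\bigr)\log|t|+O(1)\qquad(t\to\infty).
\end{equation}

\subsection{Estimate at the bad places}
\begin{lemma}\label{LemLocal}
There is $c_1=c_1(G)>0$ such that, if $m$ is large in terms of $G$, then $\Phi(t)=O(|t-v|^{c_1mR})$ near each $v\in S$.
\end{lemma}

\begin{proof}
Write $t-v=u^e$, where $e\le3^{4G^2}$ is the order of the local monodromy on $Z[3]$. Over the $u$-disc the N\'eron model $\cN'$ is semi-stable, say of toric rank $\rho$. In a suitable symplectic basis,
\[
\tau=\tau_0(u)+\frac{\log u}{2\pi\sqrt{-1}}\begin{pmatrix}0&0\\0&Q\end{pmatrix}.
\]
Here $Q$ is integral and positive definite of size $\rho$, the matrix $\tau_0$ is holomorphic at $0$, and the upper left block of $\im\tau_0(0)$ is positive definite. The $\partial/\partial z_j$ form a basis of $\Lie(\cN')$. By \eqref{EqEdi}, the $\xi_i$ and $1/\gamma$ are holomorphic at $u=0$. So $\Phi=O(|D|)$, and it suffices to prove $D=O(|u|^{cmR})$ for some $c=c(G)>0$.

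\smallskip
\noindent\emph{Case $\rho\ge1$.} Distinct points of $\frac1m\Z^\rho$ are at $Q$-distance at least $1/m$. So for $m\ge4$, the $Q$-ball of radius $1/8$ contains at most $(1+m/4)^\rho\le m^\rho/2$ of them. Write $n''$ for the last $\rho$ coordinates of $n$. Then at least $R/2$ of the classes $a$ satisfy $Q(n'')\ge1/64$ for all $n\in a+\Z^G$.

For small $u$, the matrix $\im\tau$ stays uniformly positive definite after half of its logarithmic term is removed. So the $n$-th term of $\theta_a(\tau,0)$ has modulus at most $\exp(-c'|n|^2)\,|u|^{mQ(n'')/4}$, with $c'>0$. Hence all entries of the matrix defining $D$ are bounded, and at least $R/2$ columns are $O(|u|^{m/256})$. Thus $D=O(|u|^{mR/512})$.

\smallskip
\noindent\emph{Case $\rho=0$.} Let $X$ be the fibre of $\cN'$ at $u=0$. A generator of inertia acts on $X$ by a polarized automorphism $\sigma$ with $\sigma^e=1$. As $v$ is a bad place, $\sigma\ne1$. Put $X_1=\ker(\sigma-1)^0$, of codimension $k\ge1$, and $X_2=(\sigma-1)X$. The vectors $\xi_i(0)$ are fixed by $\sigma$, so they lie in $\Lie X_1$.

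The subvarieties $X_1$ and $X_2$ are complementary. The endomorphism $1+\sigma+\dots+\sigma^{e-1}$ is $e$ on $X_1$ and $0$ on $X_2$, so $X_1\cap X_2\subseteq X_1[e]$. This intersection is the kernel of the polarization induced on $X_1$ \cite[\S12.1]{BL}. Hence $h^0(X_1,L_m)\le e^Gm^{G-k}$.

The conormal bundle of $X_1$ is trivial. So vanishing to order $j$ along $X_1$ imposes at most $j^ke^Gm^{G-k}$ conditions on $H^0(X,L_m)$. For $j=\lfloor m/(2e^G)\rfloor$ this number is at most $R/2$. We obtain at least $R/2$ independent constant combinations $\theta$ of the $\theta_a$ such that $\theta(\tau(0),\cdot)$ vanishes to order $j$ along $\Lie X_1$.

By the heat equation, each derivative in $\tau$ is a second derivative in $z$. So $\theta$, as a function of $(\tau,z)$, vanishes to order at least $j/2$ along $\{\tau(0)\}\times\Lie X_1$. It follows that
\[
\theta\Bigl(\tau(u),\sum\nolimits_i s_i\xi_i(u)\Bigr)=O(|u|^{j/2})\qquad\text{uniformly for }|s_i|\le1 .
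\]
Cauchy's estimate gives the same bound for each derivative in $s$ at $0$. Thus $D=O(|u|^{jR/4})$, and $j\ge m/(4e^G)$ for large $m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropTheta}]
By Lemma~\ref{LemLocal}, the function $\log\Phi-c_1mR\sum_{v\in S}\log|t-v|$ extends subharmonically to $\C$. By the maximum principle it cannot tend to $-\infty$ at infinity. Comparison with \eqref{EqInfinity} gives the inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmSlope}}
Take $Z=Z(A)$, so that $G=8g$, $S(Z)=S(A)$ and $h(Z)=8h(A)$. The Lie algebra of the N\'eron model of $A$ has a summand $\ell\simeq\cO(-\mu(A))$. Let $\ell_1,\dots,\ell_8$ be the images of its eight copies under $A^8\to Z$, and let $\kappa=\max\{\mu(A),0\}$.

The smallest abelian subvariety of $A^8_{\overline{K_0}}$ tangent to these copies is Galois stable. If it were proper, it would be killed by a non-zero $K_0$-homomorphism $A^8\to A$. As $A$ is simple, some component of this homomorphism is an isogeny, and its differential does not kill $\ell$. So the hypothesis of Proposition~\ref{PropTheta} holds. Together with \eqref{EqArakelov}, the proposition gives
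\[
c_1m\,\#S(A)\le 4h(A)+\Lambda\kappa\le 8g\,\#S(A)+\Lambda\kappa .
\]
Fix $m$, depending only on $g$, with $c_1m\ge8g+1$. Then $\#S(A)\le\Lambda\kappa$. As $A$ is not constant, $S(A)\neq\emptyset$, so $\kappa=\mu(A)\ge1$. The bound for $h(A)$ follows from \eqref{EqArakelov}. \qed

\medskip
Summing over the simple factors, we obtain
\begin{equation}\label{EqBadPlaces}
\#S(A)\le C(g)\,h(A)\qquad\text{for every traceless }A/K_0\text{ of dimension }g.
\end{equation}

\section{Jet differentials and sequences of rational curves}\label{SecJets}

Fix a non-principal ultrafilter on $\N$; the words \emph{almost all} refer to it. Fix numbers $n_\nu\ge1$. In the ultrapower of $\C(t)$, let $\bK$ be the set of classes of sequences $(f_\nu)$ with $\deg f_\nu=O(n_\nu)$. This is a field. It contains $\C(t)$ and is stable under $\partial=d/dt$.

Let $Y$ be a projective complex variety. A point $y\in Y(\bK)$ is represented by morphisms $\varphi_\nu\colon\PP^1\to Y$, and any fixed line bundle on $Y$ has degree $O(n_\nu)$ on them. Let $\C\langle y\rangle\subseteq\bK$ be the differential field generated by affine coordinates of $y$. Here is the main result of this section.

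\begin{prop}\label{PropJets}
Assume $Y$ is smooth, and let $e$ be the differential transcendence degree of $\C\langle y\rangle$ over $\C$. For every $\epsilon>0$ and almost all $\nu$, the bundle $\varphi_\nu^*T_Y$ has a subbundle of rank $e$ and degree at least $-\epsilon n_\nu-2$.
\end{prop}

\subsection{Leading monomials}\label{SubsecLeading}
For a smooth variety $W$, let $J_kW\to W$ be the bundle of $k$-jets of maps $(\C,0)\to W$. The map $J_kW\to J_{k-1}W$ is an affine bundle under the pull-back of $T_W$. Let $E_{k,m}$ be the vector bundle on $W$ of functions on $J_kW$ of weight $m$, where an $i$-th derivative has weight $i$. It has a filtration with graded pieces $\bigotimes_{i\le k}\mathrm{Sym}^{l_i}\Omega_W$, indexed by the solutions of $\sum_i il_i=m$ \cite{GrG}.

Now let $W$ be smooth and projective of dimension $N$. Let $\eta_1,\dots,\eta_N$ be a basis of the rational $1$-forms, and fix $0\le p\le N$. Choose a birational morphism $\pi\colon\widetilde W\to W$, with $\widetilde W$ smooth and projective, such that the spans of $\eta_1,\dots,\eta_a$ extend to a flag of subbundles of $\pi^*\Omega_W$. Let $\ell_1,\dots,\ell_N$ be the successive quotients. Writing line bundles additively, we have $\sum_a\ell_a=\pi^*K_W$. The map $\pi$ is an isomorphism over an open set $W^0\subseteq W$ whose complement has codimension at least $2$.

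For a germ $\gamma\colon(\C,0)\to W$, put $u_{i,a}(\gamma)=(d/ds)^{i-1}\eta_a(\gamma'(s))|_{s=0}$. The generic fibre of $E_{k,m}$ has a basis consisting of the monomials $u^l$ of weight $m$ in the $u_{i,a}$, $i\le k$. Write
\[
x_a(l):=\sum\nolimits_i l_{i,a},\qquad u^l=u^\beta u^{\beta'},
\]
where $u^\beta$ involves the variables with $a\le p$ and $u^{\beta'}$ involves the others.

Order the variables lexicographically by $(i,a)$, and compare exponent vectors lexicographically, starting from the largest variable. We select the \emph{leading monomial} of a non-zero polynomial in three steps: minimize $|\beta|$, then maximize $\beta$, then maximize $\beta'$. This defines a total order on the monomials.

\begin{lemma}\label{LemLeading}
Let $M$ be a line bundle on $\widetilde W$, and let $Q$ be a global section of $\pi^*E_{k,m}\otimes M$ with leading monomial $u^l$. Then the coefficient of $u^l$ defines a regular section of $\cL_l:=M+\sum_ax_a(l)\ell_a$ over $W^0$.
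\end{lemma}

\begin{proof}
Consider another frame $\eta'_a=\sum_{b\le a}c_{ab}\eta_b$. By the Leibniz rule,
\[
u'_{i,a}=\sum_{b\le a}c_{ab}u_{i,b}+\sum_{j<i,\ b\le a}f_{j,b}\,u_{j,b},
\]
where the $f_{j,b}$ involve only jets of order less than $i$. This substitution preserves the ideal $I=(u_{i,a}:a\le p)$. On the graded ring of $I$ it is triangular in each of the two groups of variables. So it preserves leading monomials, and it multiplies the leading coefficient by $\prod_ac_{aa}^{x_a(l)}$. This is the transformation rule of $\cL_l$. Near any point of $W^0$ we may use a regular frame adapted to the flag, and in such a frame all coefficients of $Q$ are regular.
\end{proof}

\subsection{Existence of an auxiliary section}
Fix an ample line bundle $H$ on $\widetilde W$.

\begin{lemma}\label{LemSection}
Let $\epsilon>0$ be rational. There are positive integers $k,m,\tau$ with $\epsilon\tau\in\Z$, and a non-zero section
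\[
Q\in H^0\bigl(\widetilde W,\pi^*E_{k,m}\otimes M\bigr),\qquad M:=\tau(\epsilon H-\pi^*K_W),
\]
whose leading monomial $u^l$ satisfies $|x_a(l)-\tau|\le\epsilon\tau$ for all $a$.
\end{lemma}

\begin{proof}
Choose $0<\delta\le\epsilon$ such that $\epsilon H+\sum_a\delta_a\ell_a$ is ample whenever all $|\delta_a|\le\delta$. Put $H_k=\sum_{i\le k}1/i$ and $\tau=mH_k/(kN)$, with $m$ sufficiently divisible. Write $X_a=x_a(l)/\tau$, so that
\[
\cL_l=\tau\Bigl(\epsilon H+\sum\nolimits_a(X_a-1)\ell_a\Bigr).
\]
Call $l$ \emph{typical} if $|X_a-1|\le\delta$ for all $a$. Let $R$ be the number of monomials of weight $m$. Below we let first $m\to\infty$ and then $k\to\infty$, and $o(1)$ refers to this double limit.

\smallskip
\noindent\emph{Step 1: almost all monomials are typical.} As $m\to\infty$, the points $y_{i,a}=il_{i,a}/m$ become uniformly distributed on the standard simplex with $kN$ vertices. For the uniform measure, each $kNy_{i,a}$ has mean $1$, variance at most $1$, and $2N$-th moment at most $(2N)!$. Distinct coordinates are negatively correlated. The variable
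\[
X_a=\sum_{i\le k}\frac{kNy_{i,a}}{iH_k}
\]
is a convex combination of these. So it has mean $1$, variance at most $2/H_k^2$, and $2N$-th moment at most $(2N)!$. Since $H_k\to\infty$, the inequalities of Chebyshev and Cauchy--Schwarz give
\begin{equation}\label{EqAtypical}
\sum_{l\text{ not typical}}\Bigl(1+\sum\nolimits_aX_a\Bigr)^N=o(1)\,R .
\end{equation}

\smallskip
\noindent\emph{Step 2: there are many sections.} For typical $l$, the class $\cL_l/\tau$ lies in a fixed compact subset of the ample cone. By Kodaira vanishing and Riemann--Roch, $h^1(\cL_l)=0$ and $h^0(\cL_l)\ge c\tau^N$ for large $m$, with $c>0$ independent of $k$.

For fixed line bundles $L_j$ on a projective variety of dimension $N$, we have the standard bound $h^i(\sum_j b_jL_j)\le C(1+\sum_j|b_j|)^N$. (Write the $L_j$ as differences of very ample divisors and induct on the dimension.) We apply it on $\widetilde W$. We also apply it on $W$, to which line bundles on $W^0$ and their sections extend uniquely. With \eqref{EqAtypical}, we get
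\begin{equation}\label{EqSmall}
\sum_{l\text{ not typical}}\bigl(h^1(\widetilde W,\cL_l)+h^0(W^0,\cL_l)\bigr)=o(1)\,R\tau^N .
\end{equation}
Refine the Green--Griffiths filtration by means of the flag. This filters $\pi^*E_{k,m}\otimes M$ with graded pieces the $\cL_l$. As $h^0-h^1$ is superadditive in short exact sequences,
\[
h^0\bigl(\widetilde W,\pi^*E_{k,m}\otimes M\bigr)\ge(c-o(1))\,R\tau^N .
\]

\smallskip
\noindent\emph{Step 3: conclusion.} Filter this space of sections by leading monomial. By Lemma~\ref{LemLeading}, the graded piece of index $l$ injects into $H^0(W^0,\cL_l)$. By \eqref{EqSmall}, the pieces whose index is not typical have total dimension $o(1)R\tau^N$. So some section has a typical leading monomial.
\end{proof}

\subsection{Proof of Proposition~\ref{PropJets}}
\subsubsection{Choice of $W$}
Let $F_j\subseteq\bK$ be the field generated over $\C$ by $t$ and the derivatives of order $\le j$ of the coordinates of $y$. Choose $k_0\ge1$ such that $F_j/F_{j-1}$ has transcendence degree $e$ for all $j\ge k_0$ \cite[II, \S12]{Kol}. Let $w_1,\dots,w_p$ be a transcendence basis of $F_{k_0-1}$ over $\C(t)$, and let $z_1,\dots,z_e$ be one of $F_{k_0}$ over $F_{k_0-1}$.

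Differentiating algebraic relations shows that $F_{k_0+j}=F_{k_0}(\partial z,\dots,\partial^jz)$. By counting transcendence degrees,
\begin{equation}\label{EqIndependent}
\text{the $\partial^iz_b$, with $i\ge1$ and $b\le e$, are algebraically independent over $F_{k_0}$.}
\end{equation}

The field $F_{k_0}$ is the residue field of the point of $\PP^1\times J_{k_0}Y$ given by $t$ and the $k_0$-jet of $y$. Let $W$ be a smooth projective model of $F_{k_0}$ with a morphism $\psi\colon W\to\PP^1\times\overline J$, where $\overline J$ is a projective compactification of $J_{k_0}Y$. The map $\psi$ is birational onto its image. Since $\partial w_a\in F_{k_0}$, we may apply \S\ref{SubsecLeading} to the frame
\[
\eta_a=dw_a-(\partial w_a)\,dt\quad(a\le p),\qquad dt,\qquad dz_1,\dots,dz_e .
\]

The inclusion $F_{k_0}\subseteq\bK$ is represented by morphisms $f_\nu\colon\PP^1\to\widetilde W$. Any given proper closed subset contains almost none of their images. For almost all $\nu$ we have $f_\nu^*\eta_a=0$ for $a\le p$. The degrees $d_a:=\deg f_\nu^*\ell_a$ and $d_H:=\deg f_\nu^*H$ are $O(n_\nu)$.

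Let $\cV\subseteq\pi^*T_W$ be the subbundle annihilated by $\eta_1,\dots,\eta_p$. It has rank $e+1$, and $\deg f_\nu^*\cV=-\sum_{a>p}d_a$.

\subsubsection{The degree of $\cV$}
Take $Q$ from Lemma~\ref{LemSection}, with leading monomial $u^l=u^\beta u^{\beta'}$. Let $Q_\beta\neq0$ be the coefficient of $u^\beta$ in $Q$. It is a polynomial over $F_{k_0}$ in the jets of $t$ and of the $z_b$.

For a polynomial $c(s)=c_1s+\dots+c_ks^k$ over $\C$, let $\sigma(t)$ be the $k$-jet of $s\mapsto\pi f_\nu(t+c(s))$. Translations act on all of $\PP^1$. So $\sigma$ is a section, defined also at $\infty$, of the smooth bundle $(\pi f_\nu)^*J_kW\to\PP^1$.

The variables $u_{i,a}$ with $a\le p$ vanish along $\sigma$. The $i$-th jet of $t$ takes the value $i!\,c_i$. The $i$-th jet of $z_b$ takes the value $c_1^i\partial^iz_b$ plus a $\C$-linear combination of lower derivatives. So by \eqref{EqIndependent} we can choose $c$, with $c_1\ne0$, such that $Q_\beta$ is not identically zero along $\sigma$ for almost all $\nu$.

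Let $\cC$ be the conormal bundle of $\sigma$. The tower of jet bundles and our flag give $\cC$ a full flag of subbundles. Its graded pieces are the $f_\nu^*\ell_a$, indexed by $(i,a)$, and at the generic point it is the flag spanned by the $du_{i,a}$.

The section $Q$ vanishes along $\sigma$ to order at least $|\beta|$. So it defines a global section of $\mathrm{Sym}^{|\beta|}\cC\otimes f_\nu^*M$, whose largest term is $Q_\beta(\sigma)\,du^\beta\ne0$. Passing to the corresponding graded piece, we obtain a non-zero global section of $f_\nu^*(M+\sum_{a\le p}x_a(l)\ell_a)$. Hence
\[
0\le\tau\Bigl(\epsilon d_H-\sum_{a}d_a\Bigr)+\sum_{a\le p}x_a(l)\,d_a .
\]
Dividing by $\tau$ gives
\begin{equation}\label{EqDegV}
\deg f_\nu^*\cV\ge-\epsilon\Bigl(d_H+\sum_{a\le p}|d_a|\Bigr)\ge-C\epsilon n_\nu ,
\end{equation}
where $C$ does not depend on $\epsilon$.

\subsubsection{Back to $Y$}
Let $V$ be the kernel of $dt\colon f_\nu^*\cV\to T_{\PP^1}$. It has rank $e$ and degree at least $\deg f_\nu^*\cV-2$. The curve $\psi\pi f_\nu$ sends $t$ to the pair formed by $t$ and the $k_0$-jet of $s\mapsto\varphi_\nu(t+s)$. So it lies entirely in the smooth variety $\PP^1\times J_{k_0}Y$.

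The bundle $V$ is annihilated by $dt$ and the $dw_a$, hence by the differentials of generators of $F_{k_0-1}$. Therefore $d\psi$ maps $V$ into the relative tangent bundle of $J_{k_0}Y\to J_{k_0-1}Y$ along the curve, which is $\varphi_\nu^*T_Y$. This map is generically injective for almost all $\nu$. Take the saturation of its image, and replace $\epsilon$ by a rational number less than $\epsilon/C$ in \eqref{EqDegV}. \qed

\section{A differential equation for the points of bounded height}\label{SecODE}

Call a principally polarized $(A,\lambda)$ over $K_0$ \emph{$T$-balanced} if $\mu(A)\ge1$ and $h(A)\le T\mu(A)$. Such an $A$ is traceless.

\subsection{A parameter space}
Let $\cX\to A_{g,3}$ be the universal family and let $\Gamma=\mathrm{Sp}_{2g}(\Z/3\Z)$. Let $U'\subseteq A_{g,3}\times\C^\Gamma$ be the open set where the coordinates of $\C^\Gamma$ are pairwise distinct. The group $\Gamma$ acts freely on $U'$. So $\cX$ descends to a principally polarized abelian scheme $\cA$ over the smooth variety $U:=U'/\Gamma$.

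Fix an embedding $\cA\subseteq\PP^N\times U$. Fix also a smooth projective compactification $\overline U$ whose boundary $D_U$ is a simple normal crossings divisor, and compute heights on $U$ in an embedding of $\overline U$.

\begin{lemma}\label{LemParameter}
Every traceless principally polarized $A/K_0$ of dimension $g$ is the fibre of $\cA$ at a point $b\in U(K_0)$ with $h(b)\le C_1(g)\,h(A)$.
\end{lemma}

\begin{proof}
The level structures on $A$ define a $\Gamma$-cover $B'\to\PP^1$, possibly disconnected, which is \'etale outside $S(A)$. By Riemann--Hurwitz and \eqref{EqBadPlaces}, a component $B'_0$ has genus $O(h(A))$. Note also that $h(A)\ge1$.

By Riemann--Roch, there is a non-constant function $x$ on $B'_0$ of degree $O(h(A))$ whose only pole is an unramified point. Write the other components as $\gamma_jB'_0$ with $j\ge1$, and extend $x$ to them by $x\circ\gamma_j^{-1}+j$. Then the $\Gamma$-translates of $x$ are pairwise distinct on each component. We obtain a $\Gamma$-equivariant rational map from $B'$ to $U'$, and hence the point $b$. The height bound follows from (H1) and (H2).
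\end{proof}

For each $A$ we choose such a $b$. This gives an embedding $A\subseteq\PP^N_{K_0}$.

\subsection{Negativity of the tangent bundle}
Let $\cA^s$ be the $s$-fold fibre power of $\cA$ over $U$. It is essential that the constant in the next lemma does not depend on $s$.

\begin{lemma}\label{LemNegative}
There is $C_2=C_2(g)$, and for each $s$ a smooth projective compactification $Y_s$ of $\cA^s$, with the following property. Let $\varphi\colon\PP^1\to Y_s$ come from a point of $\cA^s(K_0)$ above $b\in U(K_0)$, and assume $\mu(\cA_b)\ge0$. Then every subbundle $V\subseteq\varphi^*T_{Y_s}$ of rank $e$ satisfies
\[
\deg V\le C_2\,h(b)-(e-\dim U)\,\mu(\cA_b).
\]
\end{lemma}

\begin{proof}
We use the following result \cite[VI, Thm.~1.1]{FC}, \cite[Thm.~2.15]{Lan}. There are smooth projective compactifications $\overline\cX\to\overline A_{g,3}$ with normal crossings boundaries, such that the relative logarithmic tangent bundle is the pull-back of the Lie algebra of the universal semi-abelian scheme. This identification extends the one given by invariant vector fields.

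Let $Y'=\cA^s\times_UU'$, an \'etale $\Gamma$-cover of $\cA^s$. Using all $\Gamma$-translates of its $s$ projections to $\cX$, embed $Y'$ equivariantly in $(\overline\cX\times\dots\times\overline\cX)^\Gamma\times(\PP^1)^\Gamma$, and let $\overline{Y'}$ be its closure. Choose $Y=Y_s$ so that $D:=Y\setminus\cA^s$ is a simple normal crossings divisor and there are morphisms $Y\to\overline{Y'}/\Gamma$ and $q\colon Y\to\overline U$. As $\cA^s\to U$ is proper, $D$ is the support of $q^*D_U$. Thus $D\le q^*D_U$.

Put $V_1=V\cap\varphi^*T_Y(-\log D)$, and let $V_2$ be the kernel of $V_1\to b^*T_{\overline U}$. We have
\[
\deg V-\deg V_1\le\deg\varphi^*D\le\deg b^*D_U=O(h(b)).
\]
Also $\deg(V_1/V_2)\le O(h(b))$, because $T_{\overline U}$ is a subbundle of a sum of copies of an ample line bundle. Both constants depend only on $\overline U$. The rank of $V_2$ is at least $e-\dim U$. So it suffices to prove that $V_2\subseteq\Lie(\cN)^s$, where $\cN$ is the N\'eron model of $\cA_b$.

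Fix $v\in\PP^1$. Take coordinates $y_i$ centred at $\varphi(v)$ in which $D=\{y_1\cdots y_j=0\}$. Let $\Delta$ be the polydisc obtained by extracting roots of order $\#\Gamma$ of $y_1,\dots,y_j$. The map $\Delta\to Y$ induces an isomorphism of logarithmic tangent bundles. Away from the boundary it lifts to $Y'$. The lift extends to a map $\Delta\to\overline{Y'}$, because $\overline{Y'}\to\overline{Y'}/\Gamma$ is finite. We get $s$ holomorphic maps $\Delta\to\overline\cX$. They send the complement of the boundary into $\cX$, so they induce maps of logarithmic tangent bundles.

After a ramified base change, the germ of $\varphi$ at $v$ lifts to $\Delta$. The universal semi-abelian scheme then pulls back to the identity component of the new N\'eron model $\cN'$. A local section of $V_2$ is logarithmic and vertical, so each of its $s$ components lies in $\Lie(\cN')$. It is also defined before the base change. By \eqref{EqEdi}, it lies in $\Lie(\cN)^s$.
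\end{proof}

\subsection{The equation}
\begin{thm}\label{ThmODE}
For all $g$ and $T$ there are $s$ and a non-zero $\Pi\in\Q\{X_1,\dots,X_s\}$ with the following property. Let $(A,\lambda)$ be $T$-balanced of dimension $g$, and let $x$ be a ratio of two coordinates on $\PP^N$. Then $\Pi(x(P_1),\dots,x(P_s))=0$ for all $P_1,\dots,P_s\in\Sigma_T(A,\lambda)$ at which the denominator of $x$ is non-zero.
\end{thm}

\begin{proof}
It suffices to treat one ratio $x$ and multiply the resulting polynomials. Take $s>\dim U+C_1C_2T+3$, and suppose that no $\Pi$ works. Enumerate the non-zero elements of $\Q\{X_1,\dots,X_s\}$ as $\Pi_1,\Pi_2,\dots$. For each $\nu$, choose a $T$-balanced $A_\nu$ and points $P_{\nu,1},\dots,P_{\nu,s}\in\Sigma_T(A_\nu)$ on which the product $\Pi_1\cdots\Pi_\nu$ does not vanish.

Form $\bK$ with $n_\nu=\mu(A_\nu)$. By Lemma~\ref{LemParameter} and (H3), these data define a point $y\in\cA^s(\bK)$. The $s$ elements $(x(P_{\nu,i}))_\nu$ of $\C\langle y\rangle$ are differentially independent over $\Q$. They remain so over $\C$, because constants are differentially algebraic. So $\C\langle y\rangle$ has differential transcendence degree $e\ge s$.

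Apply Proposition~\ref{PropJets} to $Y_s$ with $\epsilon=1$, and then Lemmas~\ref{LemNegative} and \ref{LemParameter}. For almost all $\nu$ we get
\[
-n_\nu-2\le C_1C_2T\,n_\nu-(e-\dim U)\,n_\nu .
\]
As $n_\nu\ge1$, this contradicts the choice of $s$.
\end{proof}

By Theorem~\ref{ThmSlope}, a $K_0$-simple traceless principally polarized $A$ is $2g\Lambda$-balanced. So Theorem~\ref{ThmODEIntro} follows from Theorem~\ref{ThmODE}, applied with $\max\{T,2g\Lambda\}$.

\section{Counting the solutions}\label{SecCount}

The following lemma is a variant of \cite[Thm.~2.3.2]{Huang}.

\begin{lemma}\label{LemBezout}
Given $N,k,\Delta\ge1$, there is $C$ such that the following holds for every integer $H\ge1$. Let $X\subseteq\mathbb A^N_{K_0}$ be defined by polynomials over $\C[t]$ of degree $\le\Delta$ in the variables and $\le H$ in $t$. Assume that $X(K_0)$ has only finitely many points of any bounded height. Let $Q_1,\dots,Q_N$ be non-zero differential polynomials in one unknown over $\C[t]$, of order $\le k$ and with the same degree bounds. Then
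\[
\#\{x\in X(K_0):\deg x_i\le H\text{ and }Q_i(x_i)=0\text{ for all }i\}\le(2H)^C .
\]
\end{lemma}

\begin{proof}
The separant of a differential polynomial is its partial derivative with respect to the highest derivative that occurs in it. Taking separants at most $\Delta$ times leads from $Q_i$ to a non-zero element of $\C[t]$. So, at the cost of a factor $\Delta^N$, we may count only the points with $S_i(x_i)\ne0$ for all $i$, where $S_i$ is the separant of $Q_i$. These points are finite in number. After translating $t$, we may assume that they are all regular at $0$ and that no $S_i(x_i)$ vanishes there.

Let $k_i$ be the order of $Q_i$. Let $\cC$ be the set of initial conditions $c=(c_{ij})_{j\le k_i}$ with $Q_i(0,c_i)=0\ne S_i(0,c_i)$ for all $i$. Each $c\in\cC$ determines a unique formal solution $x(c)\in\C[[t]]^N$. Put $M=(N\Delta+2)H+k+1$. Repeated differentiation of $Q_i=0$ shows that the first $M$ coefficients of $x(c)$ are polynomials in $c$ of degree $O(M)$, divided by $\prod_iS_i(0,c_i)^{2M}$.

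Let $\cC'\subseteq\cC$ be defined by the following two conditions.
\begin{enumerate}
\item[(a)] The equations of $X$ hold at $x(c)$ modulo $t^M$.
\item[(b)] For each $i$ there are polynomials $p_i$ and $q_i\ne0$, of degree $\le H$, such that $q_i\,x_i(c)\equiv p_i\pmod{t^M}$.
\end{enumerate}
Condition (b) is the vanishing of the minors of size $H+1$ of a matrix of coefficients of $x_i(c)$. So $\cC'$ is open in a closed set defined by equations of degree $O(H^2)$ in at most $N(k+1)$ variables. The points to be counted inject into $\cC'$.

We claim that $\cC'$ is finite. Let $c\in\cC'$ and put $r_i=p_i/q_i$. Then $r_i\equiv x_i(c)$ modulo $t^{M-H}$. If $f$ is one of the equations of $X$, then $f(r)$ is a rational function of degree at most $(N\Delta+1)H$ that vanishes to order at least $M-H$. So $f(r)=0$, and $r$ is a point of $X(K_0)$ of bounded height. Since $M-H>k$, the point $r$ determines $c$. This proves the claim.

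By B\'ezout's inequality for isolated points, $\#\cC'=O(H^{2N(k+1)})$.
\end{proof}

\begin{thm}\label{ThmBalanced}
There is $C=C(g,T)$ such that $\#\Sigma_T(A,\lambda)\le(2h(A))^C$ for every $T$-balanced $(A,\lambda)$ of dimension $g$.
\end{thm}

\begin{proof}
It suffices to count the points in one standard affine chart of $\PP^N$. By Lemma~\ref{LemParameter} and (H3), their coordinates have degree $O(h(A))$. Specializing the equations of $\cA$ at $b$, we see that $A$ is defined by equations of bounded degree whose coefficients have degree $O(h(A))$.

Let $x$ be one of the coordinates, and let $\mathfrak X\subseteq K_0$ be its set of values on our points. The polynomial $\Pi$ of Theorem~\ref{ThmODE} vanishes on $\mathfrak X^s$. If $s>1$, regard $\Pi$ as a polynomial in $X_s$ and its derivatives. If all its coefficients vanish on $\mathfrak X^{s-1}$, replace $\Pi$ by a non-zero coefficient and repeat. Otherwise, substitute a point of $\mathfrak X^{s-1}$ at which some coefficient is non-zero.

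After clearing denominators, we end with a non-zero differential polynomial in one unknown that vanishes on $\mathfrak X$. Its order and degree are bounded in terms of $g$ and $T$, and its degree in $t$ is $O(h(A))$. Lemma~\ref{LemBezout} applies by the Lang--N\'eron theorem, with $H=O(h(A))$.
\end{proof}

\section{Proofs of the main results}\label{SecProofs}

Choose an embedding $K_0\subseteq K$ of degree $\gon(B)\le d$.

\subsection{Descent to a curve of small genus}
The genus of $B$ appears in \eqref{EqWeil}. The next lemma removes it from our bounds.

\begin{lemma}\label{LemDescent}
There is $C=C(g,d)$ with the following property. Let $(A,\lambda)$ be $K$-simple of dimension $g$, and let $H\ge\max\{\hst(A),1\}$. Let $\Sigma\subseteq A(K)$ be a set of points with $\hat h_\lambda\le H$ that contains a non-torsion point. Then $(A,2\lambda)$ has a model $A'$ over an intermediate field $K_0\subseteq K'\subseteq K$ such that $\Sigma\subseteq A'(K')$, and both $h(A')$ and the genus of $K'$ are at most $CH$.
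\end{lemma}

\begin{proof}
Let $P_0\in\Sigma$ be non-torsion. Its multiples are Zariski dense, since $A$ is $K$-simple. Place $P_0$ in each of the eight factors of $A^8$, and let $Q_1,\dots,Q_8$ be the images in $Z=Z(A)$. These points generate a Zariski dense subgroup, so the tuple $(Z,Q_1,\dots,Q_8)$ has no non-trivial geometric automorphism.

Principally polarized tuples without automorphisms have a fine moduli space $U_1$. It is the quotient by $\mathrm{Sp}_{16g}(\Z/3\Z)$ of the free locus in the eighth fibre power of the universal family over $A_{8g,3}$. Let $\mathcal Z\to U_1$ be the universal abelian scheme, and let $b\in U_1(K)$ be the point given by our tuple. Applying (H1)--(H3) over $K(Z[3])$ gives $h(b)=O(H)$. By (H3) again, the points of $\Sigma\subseteq\mathcal Z(K)$ have height $O(H)$.

Let $K'$ be generated over $K_0$ by the affine coordinates of $b$ and of these points. At most $d$ of the coordinates suffice, and a general $\C$-linear combination of them is a primitive element. It has degree $O(H)$, while $t$ has degree at most $d$. By Riemann's inequality, $K'$ has genus $O(H)$.

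The fibre $\mathcal Z_b$ is a model of $Z$ over $K'$. Let $A'$ be the Zariski closure of the multiples of $P_0$ in it, with the induced polarization. This is a model of $(A,2\lambda)$, and $\Sigma\subseteq A'(K')$. It has good reduction except at the places where $b$ meets the boundary of $U_1$, and there are $O(H)$ such places. So $h(A')=O(H)$ by \eqref{EqStable}.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmMain}}
Write $h=h^*(A)$ and $\Sigma=\Sigma_T(A,\lambda)$. Implied constants depend on $g$, $d$ and $T$. If $\Sigma$ consists of torsion points, Theorem~\ref{ThmLY} gives the result. Otherwise apply Lemma~\ref{LemDescent} with $H=\max\{T,1\}h$, and put $A_1=\Res_{K'/K_0}A'$. This abelian variety is traceless, of dimension at most $gd$. By \eqref{EqWeil}, $h(A_1)=O(h)$.

Let $A_2$ be a $K_0$-simple abelian subvariety of $A_1$. By adjunction there is a non-zero homomorphism $(A_2)_K\to A$, and it is surjective because $A$ is simple. So $A$ is an isogeny factor of $(A_2)_K$. By \eqref{EqBaseChange},
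\[
h(A)\le h((A_2)_K)\le d\,h(A_2).
\]
Theorem~\ref{ThmSlope} now gives $\mu(A_2)\ge1$ and $\mu(A_2)\gg h(A)$. As $\mu(A_1)$ is the minimum of the $\mu(A_2)$, we obtain $\mu(A_1)\ge1$ and $\mu(A_1)\gg h$.

Put $Z_1=Z(A_1)$. Then $\mu(Z_1)=\mu(A_1)$ and $h(Z_1)=8h(A_1)$. By \S\ref{SubsecTricks}, $\Sigma$ injects into $Z_1(K_0)$ as a set of points of height $O(h)$. Hence there is $T'=T'(g,d,T)$ such that $Z_1$ is $T'$-balanced and $\Sigma$ injects into $\Sigma_{T'}(Z_1)$. Theorem~\ref{ThmBalanced} gives $\#\Sigma\le(2h(Z_1))^{C'}\le(2h)^C$. \qed

\subsection{Proof of Corollary~\ref{CorReg}}
Write $h=h^*(A)$ and $\Reg=\Reg(A,\lambda)$. Constants now depend on $g$, $g(B)$ and $R$. Note that $\gon(B)\le g(B)+1$.

The Ogg--Shafarevich bound gives $r\le2g(2g(B)+\#S(A))$. Each bad place of $A$ lies above a bad place of $\Res_{K/K_0}A$. So \eqref{EqBadPlaces} and \eqref{EqWeil} give $r\le C_3h$.

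Let $P\in A(K)$ be non-torsion. Lemma~\ref{LemDescent} for $\Sigma=\{P\}$, together with \eqref{EqBaseChange}, gives $h\ll\max\{\hat h_\lambda(P),\hst(A),1\}$. By Theorem~\ref{ThmLY}, it follows that $\hat h_\lambda(P)\ge c_2h$.

A Euclidean ball of radius $\sqrt X$ in dimension $r$ contains a centred cube of side $2\sqrt{X/r}$. So the theorems of Minkowski and van der Corput give, for every $T$,
\begin{equation}\label{EqMinkowski}
\Reg\ge\Bigl(\frac{c_2h}{r}\Bigr)^r\qquad\text{and}\qquad
\Reg\ge\Bigl(\frac{Th}{r}\Bigr)^r\bigl(\#\Sigma_T(A,\lambda)\bigr)^{-2}.
\end{equation}
Take $T=2C_3R$. By Theorem~\ref{ThmMain}, the second inequality gives $\Reg\ge(2R)^r(2h)^{-2C}$. This proves the corollary if $2^r\ge(2h)^{2C+1}$.

Otherwise $r\le(2C+1)\log_2(2h)$, and we use the first inequality in \eqref{EqMinkowski}. It gives the result directly if $r=1$. It also does so if $h$ is bounded, since $r$ is then bounded. If $h$ is large and $r\ge2$, then $c_2h/(rR)\ge h^{1/2}$, and so $\Reg\ge R^rh$. \qed

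\end{document}
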